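# The centre manifold of the Vlasov–Maxwell system

Claude

*Autonomous unpublished manuscript*

**Abstract.** For large speed of light $c$ and plasmas of arbitrary size, we construct an exact locally invariant manifold of the three-dimensional Vlasov–Maxwell system, on which the field is a functional of the instantaneous particle density. The dynamics on it is a closed, dissipative Vlasov equation without runaway solutions. In the absence of incoming radiation, other solutions approach this dynamics at the rate $\exp(-\kappa tc\log c)$. Expanding in $1/c$ gives well-posed post-Newtonian equations of every order, with error bounds. Near every dispersive Vlasov–Poisson solution, however large, we also obtain a canonical reduction valid for all times, and a Newtonian limit that is uniform in time.

## 1. Introduction

Consider finitely many species with masses $m_a>0$ and charges $e_a$. We suppress the species index and write $F=(E,B)$ and
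$$\hat v=\frac{v}{\sqrt{m^2+|v|^2/c^2}},\qquad \mathcal LF=e(E+c^{-1}\hat v\times B),\qquad \langle h\rangle=\sum_a e_a\int h_a\,dv .$$
With $\rho=\langle f\rangle$ and $j=\langle \hat vf\rangle$, the Vlasov–Maxwell system is
$$\begin{gathered}\partial_tf+\hat v\cdot\nabla_xf+\mathcal LF\cdot\nabla_vf=0,\\ \partial_tE=c\nabla\times B-4\pi j,\quad \partial_tB=-c\nabla\times E,\quad \nabla\cdot E=4\pi\rho,\quad\nabla\cdot B=0.\end{gathered}\tag{VM}$$
Its limit $c=\infty$ is the Vlasov–Poisson system (VP), in which $B=0$ and $E$ is the Coulomb field $E_0[\rho]$.

Bauer and Kunze [BK] justified the Darwin approximation, of order $c^{-2}$. They named as the "ultimate goal" the effective equation on a centre manifold, which should be a slightly dissipative Vlasov-like equation free of runaway solutions. This paper constructs that manifold and that equation.

### Previous results

- The Newtonian limit on bounded time intervals is due to Schaeffer, Degond and Asano–Ukai [S, D, AU]. Bauer [B1] reached order $c^{-3}$ for prepared data. Han-Kwan, Nguyen and Rousset [HNR] used higher-order Darwin approximations of the linearized system.
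- Kunze–Rendall [KR] and Bauer [B2] studied models with radiation damping. In [B2, §2.4] an invariant manifold is assumed, in order to derive such a model. The dipole radiation formula was justified in [BKRR].
- Miloshevich and Burby [MB] found a slow manifold on the torus as a formal power series.
- Calogero [C1] constructed global solutions without incoming radiation for small data. Rein [R] proved stability of decaying solutions at fixed $c$.
- A uniform-in-time Newtonian limit is known for short-range potentials [HP] and for a linearized problem [Sm]. Hong and Pankavich [HP] list the convergence of scattering states of (VM) as open, even for small data.

A recent preprint [O] establishes large-data global regularity for one species. We do not use it.

### The manifold

Let $\mathbb B_r$ be the open ball of radius $r$ in $\mathbb R^3$. Put $Z_r=\overline{\mathbb B}_r\times\overline{\mathbb B}_r$ and
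$$\mathcal U_r=\{f:\ 0\le f\le r,\ \operatorname{supp}f\subset Z_r,\ \|f\|_{H^2(\mathbb R^6)}\le r\}.$$
For $R\ge1$ set
$$\Omega=\mathbb B_{3R},\qquad \tau=\frac{7R}{c},\qquad \lambda=\frac{\log c}{2\tau}=\frac{c\log c}{14R}.$$
The *incoming field* $F^{\rm in}$ of Cauchy data $F(0)$ is the solution of $\partial_t^2F^{\rm in}=c^2\Delta F^{\rm in}$ with initial value $F(0)$ and initial time derivative $c(\nabla\times B,-\nabla\times E)(0)$.

Let $D=\int x\rho\,dx$ and $Q=\int(3x\otimes x-|x|^2I)\rho\,dx$. Dots on $D$ and $Q$ denote derivatives along (VP), so these are functionals of $f$. We call a family of solutions on a fixed compact time interval *smooth* if, at one time $t_0$, the densities are bounded in every $H^k$ as $c\to\infty$.

**Theorem 1.** For every $R\ge1$ there are constants $C,c_0$ and, for $c\ge c_0$, a map $\mathcal F_c:\mathcal U_R\to H^3_{\rm loc}(\mathbb R^3;\mathbb R^6)$ with the following properties.

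**(a) Exact reduction.** We have
$$\|\mathcal F_c[f]\|_{H^3(\Omega)}\le C,\qquad \|\mathcal F_c[f]-\mathcal F_c[g]\|_{L^2(\Omega)}\le C\|f-g\|_{H^{-1}}.$$
For data in $\mathcal U_r$ with $r<R$, the equation
$$\partial_tf+\hat v\cdot\nabla_xf+\mathcal L\mathcal F_c[f(t)]\cdot\nabla_vf=0\tag{R}$$
has a unique $L^2$-continuous solution in $\mathcal U_R$, on a two-sided interval independent of $c$. For every solution of (R), the pair $(f,\mathcal F_c[f])$ solves (VM) exactly, on all of space. There are no runaways: any two solutions satisfy
$$\|f(t)-g(t)\|_{H^{-1}}\le e^{C|t|}\|f(0)-g(0)\|_{H^{-1}}.$$

**(b) Attraction.** Let $(f,F)$ solve (VM) on $[0,T]$, with $f(t)\in\mathcal U_{R/2}$, $\|f(t)\|_{H^3}\le R$ and $\|F(0)\|_{H^3(\mathbb R^3)}\le R$. Then for $\tau\le t\le T$,
$$\|F(t)-\mathcal F_c[f(t)]\|_{L^2(\Omega)}\le Ce^{-\lambda(t-\tau)}+2\sup_{\tau\le s\le t}e^{-\lambda(t-s)}\|F^{\rm in}(s)\|_{L^2(\Omega)}.\tag{1}$$
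If $E(0)$ and $B(0)$ are curl-free for $|x|>R$, the last term vanishes. In that case the solution $g$ of (R) with $g(T)=f(T)$ exists on $[0,T]$, and
$$c\|f(t)-g(t)\|_{H^2}+\|F(t)-\mathcal F_c[g(t)]\|_{H^2(\Omega)}\le Ce^{-\lambda(t-\tau)_+/3}.\tag{2}$$
The constants do not depend on $T$.

**(c) All post-Newtonian orders.** There are recursively defined polynomial maps $F_n$, independent of $R$ and $c$, such that along smooth families of solutions of (R)
$$\mathcal F_c[f]=\sum_{n=0}^Nc^{-n}F_n[f]+O(c^{-N-1})\quad\text{in }H^k(\Omega),\text{ for all }N,k.\tag{3}$$
Here $F_0,F_1,F_2$ are the Coulomb, Biot–Savart and Darwin fields, and the electric part of $F_3$ is $\frac23\dddot D$.

Let $({\rm R}_N)$ be (R) with $\mathcal F_c$ replaced by this sum. It is locally well posed for compactly supported $H^k$ data, $k\ge N+3$. Its solution with datum $f(t_0)$ exists on the whole interval for large $c$, and equals $f+O(c^{-N-1})$ in $H^k$.

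**(d) Dissipation.** There are functionals $\mathcal H_c,\mathcal P_c\ge0$ such that every solution of (R) with a $C^\infty$ datum satisfies
$$\tfrac{d}{dt}\mathcal H_c[f(t)]=-\mathcal P_c[f(t)].$$
Along smooth families, $\mathcal H_c$ tends to the energy of (VP), and
$$\mathcal P_c=\frac{2}{3c^3}|\ddot D|^2+O(c^{-5}).$$
If all ratios $e_a/m_a$ are equal, then $\mathcal P_c=\frac1{180c^5}|\dddot Q|^2+O(c^{-6})$.

**(e) Arbitrary data and times.** Let $0\le f^\circ\in C_c^\infty$, and let its (VP) solution be smooth on $[0,T]$; by [P], $T$ is arbitrary. Let $F(0)$ satisfy the constraints and be bounded in $H^3$ uniformly in $c$. Then, for all large $R$ and all $c$ large depending on $R$, the solution of (VM) satisfies the hypotheses of (b), and the solution of (R) with datum $f^\circ$ exists on $[0,T]$. If $F(0)$ is bounded in every $H^k$, the family $g$ in (b) is smooth.

Thus the initial field need not be prepared. It may contain light waves of size $O(1)$ in a bounded region. After an initial layer, the plasma follows (R) with an error smaller than every power of $1/c$.

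### The reduction for all times

As usual for centre manifolds, $\mathcal F_c$ depends on a cutoff. Our second theorem removes both the cutoff and the restriction to bounded times.

Call $0\le f^*\in C_c^\infty$ *dispersive* if its (VP) field satisfies
$$\|E_\infty(t)\|_{L^\infty}\le C(1+t^2)^{-1}\qquad\text{for all }t\in\mathbb R.$$
Dispersive data include all small data [BD] and all spherically symmetric one-species data [H]. They form an $H^3$-open set among smooth data supported in any given ball. These facts are also proved in Section 7.

The *retarded field* is $F^{\rm ret}=(-\nabla\phi-c^{-1}\partial_tA,\ \nabla\times A)$, where
$$(\phi,A)(t,x)=\int(\rho,j/c)\Big(t-\frac{|x-y|}c,\,y\Big)\frac{dy}{|x-y|}.\tag{4}$$
A solution defined for all $t\in\mathbb R$ is *isolated* if $F=F^{\rm ret}$. Write $\theta=(1+t^2)^{1/2}$ and $\tilde F(t,q)=\theta^2F(t,\theta q)$.

**Theorem 2.** Let $f^*$ be dispersive and supported in $Z_r$. For every sufficiently large $K$ there are positive constants $R,\varepsilon_0,\kappa,C,c_0$ and $\beta>\|f^*\|_{H^3}$ such that the following holds for $c\ge c_0$. Put
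$$\mathcal D=\{f^\circ\ge0:\ \operatorname{supp}f^\circ\subset Z_{r+1},\ \|f^\circ\|_{H^3}\le\beta,\ \|f^\circ-f^*\|_{L^2}\le\varepsilon_0\}.$$

**(a)** Each $f^\circ\in\mathcal D$ is the datum of exactly one isolated solution satisfying
$$\sup_t\|\tilde F(t)\|_{H^3(\mathbb B_R)}\le K.\tag{5}$$
Its particles stay in $|x|\le\theta R/2$. Two of these solutions coincide if their densities agree at any one time. For all $t\in\mathbb R$,
$$\|\tilde E-\tilde E_\infty\|_{L^2(\mathbb B_R)}+c^{-1}\|\tilde B\|_{L^2(\mathbb B_R)}\le C\big(c^{-2}+\|f^\circ-f^*\|_{L^2}\big).\tag{6}$$

**(b)** Let $f(0)=f^*$. Let $F(0)$ satisfy the constraints, be curl-free for $|x|>r$, and have $\|F(0)\|_{H^4}\le K/2$. Then the solution of (VM) exists and satisfies (5) for all $t\ge0$. There is an isolated solution $(g,G)$ from (a) with $\|g(0)-f^*\|_{L^2}\le C/c$ and
$$\|f(t)-g(t)\|_{L^2}+\|\tilde F(t)-\tilde G(t)\|_{L^2(\mathbb B_R)}\le C(1+t)^{-\kappa c\log c},\qquad t\ge1.$$

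**(c)** For these solutions, $\tilde F(t)$ converges uniformly on $\mathbb B_R$ as $t\to\infty$, and every particle has modified scattering data, defined in (22). If $f(0)=f^*$, these scattering data converge to those of (VP) as $c\to\infty$, uniformly over the particles.

Part (c) gives the convergence asked for in [HP], for large data, though without a rate. We do not settle whether every one-species datum is dispersive.

### Method

By Huygens' principle, (VM) restricted to $\Omega$ is an equation with small delay $\tau$. We follow the idea of special solutions of such equations, due to Ryabov and Driver; see Chicone [Ch].

The obstacle is the loss of derivatives in the Vlasov equation. It forces the contraction into a weak norm, in which the usual cutoff of a strong norm is not Lipschitz. We instead apply to the field the $L^2$ nearest-point projection onto a ball of $H^3$. Densities are compared in $H^{-1}$, in the spirit of Loeper [L]. The lost derivative is recovered by a version of the nonresonant smoothing of [GS, BGP] that is uniform in $c$.

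## 2. Estimates for Maxwell's equations

Fix $V\ge1$. For a sequence $M=(M_k)_{k\ge0}$ of symmetric tensor fields on $\mathbb R^3$, with $M_k$ of rank $k$, put
$$\|M\|_\alpha=\sup_kV^{-k}\|M_k\|_{H^\alpha}.$$

**Lemma 1.** Let all sources be supported in $\overline\Omega$, and let $\alpha\ge-1$. Suprema below are over $[t-\tau,t]$, and constants depend only on $R,V,\alpha$. For any $\rho,j$,
$$\|F^{\rm ret}(t)\|_{H^\alpha(\Omega)}\le C\sup\|(\rho,j)\|_{H^\alpha}.\tag{7}$$
Suppose in addition that $c\ge2V$, $M_0=\rho$, $M_1=j$, $S_0=0$, and
$$\partial_tM_k+\operatorname{div}M_{k+1}=S_k\qquad(k\ge0).\tag{8}$$
Then
$$\|F^{\rm ret}(t)\|_{H^{\alpha+1}(\Omega)}\le C\sup\big(\|M\|_\alpha+c^{-1}\|S\|_\alpha\big),\tag{9}$$
$$\|E^{\rm ret}(t)-E_0[\rho(t)]\|_{L^2(\Omega)}+c^{-1}\|B^{\rm ret}(t)\|_{L^2(\Omega)}\le Cc^{-2}\sup\big(\|M\|_2+\|S\|_1\big).\tag{10}$$

*Proof.* Choose $\zeta(s)$ vanishing for $s\le t-\tau$, equal to $1$ for $s\ge t-13R/(2c)$, and with $|\zeta'|\le Cc$. Multiplying the sources by $\zeta$ does not change (4) near $\{t\}\times\Omega$.

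By Duhamel's formula, the Fourier transform of the resulting field is a combination, with bounded coefficients, of
$$I=c\int_{t-\tau}^te^{\pm ic|\xi|(s-t)}\zeta(s)\,c^{-k}\hat M_k(s,\xi)\,ds,\qquad k=0,1.$$
Since $c\tau=7R$, this proves (7).

Put $\omega=\pm\xi/|\xi|$. With brackets denoting contraction, define
$$\Psi=\sum_{l\ge0}c^{-k-l}\hat M_{k+l}[\omega^{\otimes l}],\qquad \Sigma=\sum_{l\ge0}c^{-k-l}\hat S_{k+l}[\omega^{\otimes l}].$$
Their inverse Fourier transforms have $H^\alpha$ norms at most $2\|M\|_\alpha$ and $2\|S\|_\alpha$. By (8),
$$\partial_s\Psi\pm ic|\xi|\Psi=\pm ic|\xi|\,c^{-k}\hat M_k+\Sigma.$$
Integration by parts therefore gives
$$\pm i|\xi|I=\Psi(t)-\int_{t-\tau}^te^{\pm ic|\xi|(s-t)}(\zeta'\Psi+\zeta\Sigma)\,ds.$$
Together with (7), this proves (9).

For (10), note that (8) bounds $\partial_t^2\rho$ and $\partial_tj$ in $L^2$ by $C(\|M\|_2+\|S\|_1)$. At time $t$, the retarded potential of $s\mapsto\rho(t)+(s-t)\partial_t\rho(t)$ is the Coulomb potential plus a constant. Apply (7), with zero current, to the Taylor remainder of $\rho$, which is $O(\tau^2)$. Finally, Minkowski's inequality in (4) gives
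$$\|\partial_tA\|_{L^2(\Omega)}+\|\nabla\times A\|_{L^2(\Omega)}\le Cc^{-1}\sup\|(\partial_tj,\nabla j)\|_{L^2}.\qquad\square$$

We use the standard local theory for (VM); see [D, AU]. For $k\ge3$, data in $H^k$ with $f$ compactly supported give a unique solution continuous in $H^k$. It continues while $\operatorname{supp}f$ and $\|f\|_{H^k}$ stay bounded. While the support is bounded, the energy inequalities
$$\tfrac d{dt}\|F\|_{H^k}\le C\|f\|_{H^k},\qquad \tfrac d{dt}\|f\|_{H^k}\le C(1+\|F\|_{H^k})\|f\|_{H^k}$$
hold uniformly in $c$. In particular, these norms change by $O(1/c)$ over times $O(\tau)$.

**Lemma 2.** Let such a solution have its particles in $\overline{\mathbb B}_R$ initially. Then $F=F^{\rm ret}+F^{\rm in}$ in the region $|x|+R<ct$, where only sources at nonnegative times enter (4). Moreover,
$$\|F^{\rm in}(t)\|_{H^3}\le2\|F(0)\|_{H^3},\qquad \int_0^\infty\|F^{\rm in}\|^2_{L^2(\Omega)}\,dt\le \frac Cc\|F(0)\|_{L^2}^2.$$
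If $F(0)$ is curl-free for $|x|>R$, then $F^{\rm in}=0$ in that region.

*Proof.* Apply Kirchhoff's formula to the wave equations for $E$ and $B$. The source term gives $F^{\rm ret}$. The data give $F^{\rm in}$ and a term from $j(0)$, which vanishes for $|x|+R<ct$.

The map $F(0)\mapsto F^{\rm in}(t)$ is a Fourier multiplier of norm at most $2$, whose kernel is supported on $|z|=ct$. Hence
$$\|F^{\rm in}(t)\|_{L^2(\mathbb B_\ell)}\le2\|F(0)\|_{L^2(\{||y|-ct|\le\ell\})}\qquad\text{for all }\ell>0.$$
Both bounds follow, and $F^{\rm in}(t)\to0$ in $L^2_{\rm loc}$ as $t\to\infty$.

In the curl-free case $F(0)$ is harmonic for $|x|>R$. So the free wave $\partial_tF^{\rm in}$ has Cauchy data supported in $\overline{\mathbb B}_R$, and it vanishes for $|x|+R<ct$. There $F^{\rm in}$ is independent of $t$, and hence zero. $\square$

## 3. Construction of the manifold

### A modified transport equation

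Choose a radial $\chi\in C_c^\infty(\Omega)$ equal to $1$ on $\mathbb B_{2R}$. Define
$$u(x,v)=\tfrac12\chi(v)\,\nabla_x\times\big(\chi(x)\,\hat v\times x\big),$$
$$\Lambda(x,v)(E,B)=e\chi(x)\Big[\tfrac12\nabla_v\times\big(\chi(v)E\times v\big)+c^{-1}\chi(v)\,\hat v\times B\Big].$$
For a field $G(t,x)$ on $\Omega$, put $b_G=(u,\Lambda G)$. Then $\operatorname{div}_xu=0$ and $\operatorname{div}_v\Lambda G=0$. The vector field $b_G$ is supported in $Z_{3R}$ and equals $(\hat v,\mathcal LG)$ on $Z_{2R}$. All derivatives of $u$ and $\Lambda$ are bounded uniformly in $c$. The equation
$$\partial_tf+b_G\cdot\nabla f=0\tag{11}$$
preserves the set $\mathcal X=\{0\le f\le R,\ \operatorname{supp}f\subset Z_{3R}\}$.

For integers $k\ge-1$, its propagator satisfies
$$\|U_G(t,s)\|_{H^k\to H^k}\le\exp\Big|\int_s^tC\big(1+\|G\|_{H^{\max(k,3)}(\Omega)}\big)\Big|.\tag{12}$$
For $k\ge0$ this is the usual energy estimate. The commutators are products $\nabla^iG\,\nabla^lf$ with $i,l\le k$ and $i+l\le k+1$. They are estimated at fixed $v$ using $H^{s_1}(\mathbb R^3)\cdot H^{s_2}(\mathbb R^3)\subset L^2$ for $s_1,s_2\ge0$, $s_1+s_2\ge2$. The case $k=-1$ follows by duality.

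For a solution of (11), the tensors
$$M_k=\langle u^{\otimes k}f\rangle,\qquad S_k=\langle (b_G\cdot\nabla u^{\otimes k})f\rangle$$
satisfy (8). Let $F^{\rm ret}[f]$ be the retarded field of $(M_0,M_1)$. Take $V=2+2\sup|u|$, which absorbs the powers of $k$ produced by differentiating $u^{\otimes k}$. Then (7) and (9) give, for $k\ge2$,
$$\begin{aligned}\|F^{\rm ret}[f](t)\|_{H^3(\Omega)}&\le C_*\sup_{[t-\tau,t]}\|f\|_{H^3},\\ \|F^{\rm ret}[f](t)\|_{H^{k+1}(\Omega)}&\le C_k\sup_{[t-\tau,t]}\big(1+c^{-1}\|G\|_{H^k}\big)\|f\|_{H^k}.\end{aligned}\tag{13}$$

Now fix $K=8R(1+C_*+C_2)$ and assume $c\ge K$. Let $\mathcal K$ be the closed ball of radius $K$ in $H^3(\Omega)$, with the $L^2$ metric. It is a closed convex subset of $L^2(\Omega)$, so the nearest-point projection $\Pi:L^2(\Omega)\to\mathcal K$ is $1$-Lipschitz. For $\mathcal K$-valued $G$ and $k\le3$, the bound (12) is at most $e^{L|t-s|}$ with $L=L(R)$.

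### Differences

Let $f_1,f_2$ be $\mathcal X$-valued solutions of (11), with continuous $\mathcal K$-valued fields $G_1,G_2$. Write $\delta$ for differences. The equation for $\delta f$ has the source $-\operatorname{div}_v(f_2\Lambda\,\delta G)$, whose $H^{-1}$ norm is at most $C\|\delta G\|_{L^2}$. Thus
$$\|\delta f(t)\|_{H^{-1}}\le e^{L|t-t_0|}\|\delta f(t_0)\|_{H^{-1}}+C\Big|\int_{t_0}^te^{L|t-s|}\|\delta G(s)\|_{L^2}\,ds\Big|.\tag{14}$$
In $\delta S_k$ write $\delta(Gf)=G_1\delta f+f_2\delta G$. Here $G_1$ is bounded in $C^1$ and $f_2$ in $L^\infty$. So (9) with $\alpha=-1$ gives
$$\|\delta F^{\rm ret}(t)\|_{L^2(\Omega)}\le C\sup_{[t-\tau,t]}\big(\|\delta f\|_{H^{-1}}+c^{-1}\|\delta G\|_{L^2}\big).$$

Since $e^{\lambda\tau}=c^{1/2}$, we have
$$Ce^{\lambda\tau}\Big(\frac1{\lambda-L}+\frac1c\Big)\le\frac12$$
for large $c$. Consequently, if $\|\delta G(s)\|_{L^2}\le d\,e^{\lambda|s-t_0|}$ on an interval containing $t_0$ and $[t-\tau,t]$, then
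$$\|\delta F^{\rm ret}(t)\|_{L^2(\Omega)}\le\Big(C\|\delta f(t_0)\|_{H^{-1}}+\frac d2\Big)e^{\lambda|t-t_0|}.\tag{15}$$

### Proof of Theorem 1(a)

Fix $f^\circ\in\mathcal X$. Given $G\in C(\mathbb R;\mathcal K)$, solve (11) with $f(0)=f^\circ$ and put $\mathcal TG=\Pi F^{\rm ret}[f]$. This is continuous in time, by (7) applied to time translates.

The space $C(\mathbb R;\mathcal K)$ is complete for the metric $\sup_te^{-\lambda|t|}\|\delta G(t)\|_{L^2}$. By (15), $\mathcal T$ is a contraction. Hence (11), coupled to $G=\Pi F^{\rm ret}[f]$, has exactly one solution on $\mathbb R$ with $f(0)=f^\circ$.

The coupled system is invariant under time translation. By uniqueness, $\Phi_tf^\circ=f(t)$ is a flow on $\mathcal X$. Define
$$\mathcal F_c[f^\circ]=F^{\rm ret}[f](0)\quad\text{on }\mathbb R^3.$$
Then $\mathcal F_c[\Phi_tf^\circ]=F^{\rm ret}[f](t)$. Applying (15) to two fixed points gives $d\le C\|\delta f^\circ\|_{H^{-1}}$, and hence the Lipschitz bound on all of $\mathcal X$.

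Next we show that the modifications are inactive near $\mathcal U_R$. Let $f(t_0)\in\mathcal U_R$. By (12) and the bound on $b_G$, there is $t_*=t_*(R)>0$ such that $f(t)\in\mathcal U_{2R}$ for $|t-t_0|\le2t_*$. For $\tau\le t_*$, (13) then gives $\|F^{\rm ret}(t)\|_{H^3(\Omega)}\le4C_2R\le K$ when $|t-t_0|\le t_*$. Thus
$$G=F^{\rm ret}[f]\quad\text{and}\quad b_G=(\hat v,\mathcal LG)\text{ on }\operatorname{supp}f,\qquad |t-t_0|\le t_*.\tag{16}$$

The sources $(M_0,M_1)$ satisfy the continuity equation at all times, so $F^{\rm ret}$ solves Maxwell's equations everywhere. It lies in $H^3_{\rm loc}$, by Lemma 1 on larger balls. By (16), $(f,F^{\rm ret})$ solves (VM) for $|t-t_0|\le t_*$.

An orbit starting in $\mathcal U_r$, $r<R$, stays in $\mathcal U_R$ for a time independent of $c$, and there it solves (R). Conversely, every solution of (R) solves (11) with $G=\Pi\mathcal F_c[f(t)]$, as does every orbit of $\Phi$. The Lipschitz bound, (14) and Gronwall's inequality give the stability estimate for this equation. In particular, every solution of (R) is an orbit of $\Phi$. $\square$

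## 4. Attraction

### Proof of Theorem 1(b)

First, $F(t)|_\Omega\in\mathcal K$. For $t\le\tau$ this follows from the local theory, and for $t\ge\tau$ from Lemma 2 and (13).

Put $g(t)=\Phi_{t-T}f(T)$, $G=\Pi F^{\rm ret}[g]$, and
$$d=\sup_{0\le t\le T}e^{\lambda t}\|F(t)-G(t)\|_{L^2(\Omega)}.$$
For $t\le\tau$ we have $\|F-G\|_{L^2}\le2K$. For $t\ge\tau$, use $F=\Pi F$, Lemma 2, and (15) with $t_0=T$:
$$\|F-G\|_{L^2}\le\|F^{\rm in}\|_{L^2}+\|F^{\rm ret}[f]-F^{\rm ret}[g]\|_{L^2}\le\|F^{\rm in}\|_{L^2}+\tfrac12de^{-\lambda t}.$$
Therefore
$$d\le4Ke^{\lambda\tau}+2\sup_{\tau\le t\le T}e^{\lambda t}\|F^{\rm in}(t)\|_{L^2(\Omega)}.$$
Since $G(T)=\mathcal F_c[f(T)]$, this proves (1) at time $T$. The same argument applies to every earlier final time.

In the curl-free case $F^{\rm in}$ drops out, and interpolation gives
$$\|F-G\|_{H^2(\Omega)}\le Ce^{-\lambda(t-\tau)_+/3}.$$
The difference $g-f$ solves (11) with the source $\Lambda(F-G)\cdot\nabla_vf$, and vanishes at $T$. Hence
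$$\|f(t)-g(t)\|_{H^2}\le C\int_t^Te^{L(s-t)}\|F-G\|_{H^2}\|f\|_{H^3}\,ds\le\frac Cc\,e^{-\lambda(t-\tau)_+/3}.$$
Since $H^2(\Omega)\subset L^\infty$, the same bound holds for the distance between the two characteristics through any point at time $T$. So $g(t)\in\mathcal U_R$ on $[0,T]$ for large $c$. By (16), $g$ solves (R) and $G=\mathcal F_c[g]$. $\square$

*Remark.* This proof also applies to any solution with the same bounds on $f$ and with $F=F^{\rm ret}$ on $\Omega$. Examples are the isolated solutions of Theorem 2 and the solutions obtained from another cutoff. After any fixed positive time, such solutions lie within $O(c^{-\kappa c})$ of our manifold, for some $\kappa>0$. In this sense the cutoff matters only beyond all orders.

### Proof of Theorem 1(e)

Choose $r$ such that the (VP) solution $f_\infty$ stays in $\mathcal U_{r/2}$ on $[0,T]$ and $\|F(0)\|_{H^3}\le r$. Use Section 3 with $r$ in place of $R$. Consider the maximal subinterval of $[0,T]$ starting at $0$ on which $f\in\mathcal U_r$ and $F|_\Omega\in\mathcal K$.

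On it, (12) gives $\|f\|_{H^3}\le e^{LT}\|f^\circ\|_{H^3}$. The local theory, Lemma 2, and (13) with $k=2$ give
$$\|F\|_{H^3(\Omega)}\le2r+2C_2r\le K/2.$$
For $t\ge\tau$, (10) gives
$$\|F-(E_\infty,0)\|_{L^2(\Omega)}\le C\|f-f_\infty\|_{L^2}+C/c+\|F^{\rm in}\|_{L^2(\Omega)}.$$
The $L^2$ estimate for $f-f_\infty$, Lemma 2 and Gronwall's inequality yield $\|f-f_\infty\|_{L^2}\le Cc^{-1/2}$.

By interpolation, $f\to f_\infty$ in $H^2$, and $F\to(E_\infty,0)$ in $L^1_tL^\infty(\Omega)$. So the characteristics converge as well, and $f\in\mathcal U_{3r/4}$ for large $c$. Both defining bounds have improved, so the interval is $[0,T]$. Any $R\ge\max(2r,e^{LT}\|f^\circ\|_{H^3})$ now works.

The same comparison, without $F^{\rm in}$, shows that $\Phi_tf^\circ$ stays in $\mathcal U_R$ on $[0,T]$.

If $F(0)$ is bounded in every $H^k$, alternate (12) and (13), using Lemma 2 for $t\ge\tau$ and the local theory for $t\le\tau$. This bounds $g(T)=f(T)$ in every $H^k$. $\square$

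## 5. The expansion: proof of Theorem 1(c)

**Regularity.** Let $f$ be a smooth family on an interval $I$. Extend it by $\Phi$ and put $F=F^{\rm ret}[f]$. Then (16) holds on the $t_*$-neighbourhood of $I$.

Suppose $F$ is bounded in $H^k(\Omega)$, $k\ge3$, on a subinterval $[a,b]\ni t_0$ of this neighbourhood. Then (12) bounds $f$ in $H^k$ there, and (13) bounds $F$ in $H^{k+1}(\Omega)$ on $[a+\tau,b]$.

Time derivatives are obtained in the same way. Bounds for $\partial_t^lf$, $l\le i$, give bounds for $\partial_t^lF$ by (7), at the cost of one delay $\tau$. The Vlasov equation then bounds $\partial_t^{i+1}f$.

Since $\tau\to0$, any fixed number of derivatives of $f$ and $F|_\Omega$ is uniformly bounded on the $t_*/2$-neighbourhood of $I$ once $c$ is large. The threshold for $c$ depends only on that number and on $R$.

**The recursion.** Put $\epsilon=1/c$ and $W_nw=\frac{(-1)^n}{n!}|x|^{n-1}*w$. Write $f^{(i)}$ and $F^{(i)}$ for time derivatives. Taylor's formula in (4) gives the following asymptotic series in every $H^k(\Omega)$:
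$$\begin{aligned}E^{(i)}&\sim-\sum_{n\ge0}\epsilon^n\nabla W_n\langle f^{(i+n)}\rangle-\sum_{n\ge0}\epsilon^{n+2}W_n\langle\hat vf^{(i+n+1)}\rangle,\\ B^{(i)}&\sim\sum_{n\ge0}\epsilon^{n+1}\nabla\times W_n\langle\hat vf^{(i+n)}\rangle.\end{aligned}\tag{17}$$
The Vlasov equation gives
$$f^{(i+1)}=-\hat v\cdot\nabla_xf^{(i)}-\sum_{l=0}^i\binom il\mathcal LF^{(l)}\cdot\nabla_vf^{(i-l)}.\tag{18}$$

Insert formal series $f^{(i)}=\sum\epsilon^nP_{n,i}[f]$ and $F^{(i)}=\sum\epsilon^nF_{n,i}[f]$, with $f^{(0)}=f$, and expand $\hat v$. Give the index $(n,i)$ the weight $n+i$. Equation (18) expresses each $P$ through terms of lower weight. Equation (17) expresses each $F$ through $P$'s of at most the same weight. This defines all coefficients uniquely.

The same induction on the weight shows that these series are asymptotic to the actual derivatives. This proves (3), with $F_n=F_{n,0}$.

Since $\nabla W_1=0$ and $B$ has no term of order zero, induction gives $P_{1,i}=0$. So the time derivatives of $f$ equal their (VP) values up to $O(c^{-2})$. With $j$ and all time derivatives computed from (VP), we obtain
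$$F_0=(-\nabla W_0\rho,0),\qquad F_1=(0,\nabla\times W_0j),\qquad F_2=(-\nabla W_2\partial_t^2\rho-W_0\partial_tj,\,0),$$
$$E_3=\frac13\int(x-y)\,\partial_t^3\rho\,dy+\int\partial_t^2j\,dy=\frac23\dddot D.$$

**The truncations lose no derivatives.** The derivatives of $|x|^{n-1}$ up to order $n+1$ are locally integrable. So $W_n$ gains $n+1$ derivatives locally, on compactly supported functions.

Fix a bounded support and $k\ge n+i+2$. Induction in (17)–(18) shows that $P_{n,i}$ and $F_{n,i}$ are finite sums of bounded multilinear maps from $H^k$ to $H^{k-i}$ and $H^{k-i}_{\rm loc}$ respectively. In particular, $F_n:H^k\to H^k_{\rm loc}$ is Lipschitz on bounded sets for $k\ge n+2$.

Let $k\ge N+3$. By (12), the usual iteration for $({\rm R}_N)$ is bounded in $H^k$ and contracts in $H^{k-1}$, on an interval independent of $c$. Its solution $f_N$ continues while its support and its $H^k$ norm stay bounded.

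The difference $f_N-f$ solves the transport equation of $f_N$ with the source
$$\mathcal L\Big(\mathcal F_c[f]-\sum_{n\le N}c^{-n}F_n[f_N]\Big)\cdot\nabla_vf.$$
While $\|f_N-f\|_{H^k}\le1$ and $\operatorname{supp}f_N\subset Z_{2R}$, this source has $H^k$ norm at most $C(\|f_N-f\|_{H^k}+c^{-N-1})$. Gronwall's inequality gives an error $O(c^{-N-1})$ for the densities, and hence for the fields and the characteristics. For large $c$ the two conditions therefore persist on all of $I$. $\square$

## 6. Dissipation: proof of Theorem 1(d)

We use the energy on outgoing light cones, as in [C2]. Let $k(v)=c^2(\sqrt{m^2+|v|^2/c^2}-m)$ be the kinetic energy, and put
$$w=\sum_a\int kf\,dv+\frac{|F|^2}{8\pi},\qquad \mathbf s=\sum_a\int k\hat vf\,dv+\frac c{4\pi}E\times B.$$
With $\omega=x/|x|$,
$$w-\frac{\omega\cdot\mathbf s}c=\sum_a\int k\Big(1-\frac{\omega\cdot\hat v}c\Big)f\,dv+\frac{|E-B\times\omega|^2+(B\cdot\omega)^2}{8\pi}\ge0.$$
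Along an orbit of $\Phi$ define
$$\mathcal H_c=\int\Big(w-\frac{\omega\cdot\mathbf s}c\Big)\Big(t+\frac{|x|}c,x\Big)dx,\qquad \mathcal P_c=\frac1{4\pi c^3}\int_{S^2}|\omega\times Y|^2\,d\omega,$$
where $Y(t,\omega)=\int\partial_tj(t+\omega\cdot y/c,\,y)\,dy$. Both are functionals of $f(t)$, because $f(t)$ determines the orbit.

The field on the cone depends only on sources at times in $[t-\tau,t+\tau]$. These sources are $C^3$ by Section 5, after increasing $c_0$. The conservation law $\partial_tw+\operatorname{div}\mathbf s=0$ holds on the cone: inside $\Omega$ by (16), and outside $\Omega$ because there is no matter there.

Expanding $|x-y|=|x|-\omega\cdot y+O(|x|^{-1})$ in the derivatives of (4) gives, on the cone and uniformly in $c$,
$$B=-\frac{\omega\times Y}{c^2|x|}+O(|x|^{-2}),\qquad E=B\times\omega+O(|x|^{-2}).$$
The second formula uses $\int\partial_t\rho(t+\omega\cdot y/c,y)\,dy=c^{-1}\omega\cdot Y$, which follows from charge conservation.

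Thus the integrand of $\mathcal H_c$ is $O(|x|^{-4})$, and dominated convergence gives its Newtonian limit. The $t$-derivative of the integrand equals $-\operatorname{div}_x[\mathbf s(t+|x|/c,x)]$. Integrate over a time interval and a large ball. The boundary flux tends to $\mathcal P_c$, which proves the energy law.

Let $\mu=\frac12\int x\times j\,dx$. Taylor's formula and $P_{1,i}=0$ give, with derivatives taken along (VP),
$$\omega\times Y=\omega\times\Big[\ddot D+c^{-1}\Big(\tfrac16\dddot Q\,\omega+\ddot\mu\times\omega\Big)\Big]+O(c^{-2}).$$
The cross term in $|\omega\times Y|^2$ is odd in $\omega$, and the spherical mean of $|\omega\times\ddot D|^2$ is $\frac23|\ddot D|^2$. This proves the first formula.

If all $e_a/m_a$ agree, then $\dot D$ and $\mu$ are multiples of the conserved momentum and angular momentum of (VP). For a symmetric trace-free matrix $X$, the spherical mean of $|\omega\times X\omega|^2$ is $|X|^2/5$. This gives the coefficient $1/180$. $\square$

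## 7. Proof of Theorem 2

In this section field norms are taken over $\mathbb B_R$. The set $\mathcal K$ is now the ball of radius $K$ in $H^3(\mathbb B_R)$, with $L^2$ projection $\Pi$. The number $\beta$ is arbitrary until Step 6. The constants $K$ and $R$ will not depend on it.

### Step 1. Expanding coordinates

Use $u=\hat v$ as the velocity variable. Then $dv=J(u)\,du$ with $J=m^3(1-|u|^2/c^2)^{-5/2}$. In a field $G$ we have $\dot u=\Gamma(u)G$, where
$$\Gamma(u)(E,B)=\frac em\sqrt{1-|u|^2/c^2}\,\big(E+c^{-1}u\times B-c^{-2}(u\cdot E)u\big).$$
We use a variant of the pseudo-conformal coordinates of [FOPW]. For $0<\eta\le1/40$ put
$$t=\sinh\sigma,\qquad\theta=\cosh\sigma,\qquad q=x/\theta,\qquad p=\theta^{-\eta}(\theta u-tq),\qquad\gamma(\sigma,q,p)=f(t,x,v).$$
We take $\eta=1/40$ unless stated otherwise. Then $u=q\tanh\sigma+\theta^{\eta-1}p$, and the characteristics satisfy
$$q'=\theta^{\eta-1}p,\qquad p'=-\eta\tanh\sigma\;p+\theta^{-\eta}\big(\Gamma(u)\tilde G(\sigma,q)-q/\theta\big).$$

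Let $\tilde G\in C(\mathbb R;\mathcal K)$. The constant of the embedding $H^3(\mathbb B_R)\subset L^\infty$ is uniform in $R\ge1$. So $|\dot u|\le CK\theta^{-2}$ while $|q|<R$, with $C$ independent of $R$. We may therefore fix $R=R(r,K)\ge2(r+1)$ so that all characteristics from $Z_{r+1}$ satisfy $|q|\le R/2$ and $|u|\le R$ for all time.

These characteristics also satisfy $|\theta^\eta p|\le C(1+|\sigma|)$, so $p$ is bounded. Outside a neighbourhood of this bounded region, cut off all terms of the vector field except the dilation $-\eta\tanh\sigma\,p$. This has no effect on data supported in $Z_{r+1}$.

In the $H^k$ energy estimate, the dilation contributes a growth rate of at most $(k+2)\eta$. All other terms are $O(\theta^{-\eta})$. As in (12), for $k\ge0$,
$$\|U_G(\sigma,\sigma')\|_{H^k\to H^k}\le\exp\Big((k+2)\eta|\sigma-\sigma'|+C\Big|\int_{\sigma'}^\sigma\theta^{-\eta}\big(1+\|\tilde G\|_{H^{\max(k,3)}}\big)\Big|\Big).\tag{19}$$
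In particular, $\|\gamma\|_{H^3}\le C\theta^{5\eta}$ for data in $\mathcal D$.

### Step 2. Uniform bounds for moments and fields

Take $V=2+2R$. Rescale the moments by $\tilde M_k=\theta^3M_k(t,\theta q)$ and $\tilde S_k=\theta^4S_k(t,\theta q)$. These do not depend on $\eta$. Changing variables, and using (8) for the last identity, we find
$$\begin{gathered}\tilde M_k=\theta^{3\eta}\sum_ae\int u^{\otimes k}J\gamma\,dp,\qquad \tilde S_k=\theta^{3\eta-1}\sum_ae\int(\Gamma\tilde G\cdot\nabla_uu^{\otimes k})J\gamma\,dp,\\ \partial_\sigma\tilde M_k=\tilde S_k-\theta^{4\eta-1}\operatorname{div}_q\sum_ae\int p\otimes u^{\otimes k}J\gamma\,dp.\end{gathered}\tag{20}$$
Hence
$$\|\tilde M\|_3\le C\theta^{8\eta},\qquad\|\tilde S\|_3+\|\partial_\sigma\tilde M\|_2\le C\theta^{9\eta-1}.$$
By interpolation, the increments of $\tilde M$ over unit $\sigma$-intervals are $O(\theta^{(17\eta-1)/2})$ in $\|\cdot\|_{5/2}$. They are summable, so $\|\tilde M\|_{5/2}\le C$.

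To apply Lemma 1 at a time $t_0$, rescale by $x=\theta_0x'$ and $t=t_0+\theta_0t'$, where $\theta_0=\theta(t_0)$. This leaves $c$ unchanged. The matter lies in $|x'|\le R(1+|t'|)/2$, so past light cones from $\mathbb B_R$ meet it only for $|t'|\le2R/c$. For $|t'|\le\tau\le\frac12$ we have $\theta/\theta_0\in[\frac12,\frac32]$ and $|\sigma-\sigma_0|\le2\tau$.

Thus Lemma 1 holds for the rescaled quantities, uniformly in $\sigma$, with suprema over $[\sigma-2\tau,\sigma]$. In particular,
$$\|\tilde F^{\rm ret}\|_{H^{7/2}}\le C,\qquad\|\tilde E^{\rm ret}-E_0[\tilde\rho]\|_{L^2}+c^{-1}\|\tilde B^{\rm ret}\|_{L^2}\le Cc^{-2}.\tag{21}$$

### Step 3. Bounds for the Vlasov–Poisson solution

We show that $\|\tilde E_\infty\|_{H^3(\mathbb R^3)}\le K_*$, with $K_*$ depending only on $f^*$. By time reversal it suffices to consider $\sigma\ge0$.

By hypothesis $\tilde E_\infty$ is bounded. So the support bounds of Step 1 hold, and $\|\tilde\rho_\infty\|_{L^\infty}\le C(1+\sigma)^3$. For densities with a fixed bounded support, the classical logarithmic estimate [Bt] reads
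$$\|\nabla E_0[\rho]\|_{L^\infty}\le C(1+\|\rho\|_{L^\infty})\log(2+\|\nabla\rho\|_{L^\infty}).$$
It shows that $y=\log(2+\|\nabla\gamma_\infty\|_{L^\infty})$ satisfies
$$y(\sigma)\le C+\eta\sigma+C\int_0^\sigma e^{-\eta s}(1+s)^3\big(1+s+y(s)\big)\,ds.$$
Gronwall's inequality gives $y\le C(1+\sigma)$. Substituting this back gives $y\le C+\eta\sigma$.

Call a quantity *slow* if it is $O(\theta^\nu)$ for every $\nu>0$. Since $\eta$ is arbitrarily small, $\|\tilde\rho_\infty\|_{W^{1,\infty}}$ is slow. By elliptic regularity, so is $\|\tilde E_\infty\|_{W^{2,6}}$.

This last norm suffices in place of $H^3$ in (19) when $k=2$, because $H^1(\mathbb R^3)\subset L^3$. Hence $\|\tilde\rho_\infty\|_{H^2}$ and $\|\tilde E_\infty\|_{H^3}$ are slow. Now (19) gives $\|\gamma_\infty\|_{H^3}\le C\theta^{5\eta}$. Step 2 with $k=0$, where $\tilde S_0=0$, bounds $\tilde\rho_\infty$ in $H^{5/2}$. So $\tilde E_\infty$ is bounded in $H^{7/2}(\mathbb R^3)$.

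From now on we assume $K\ge K_*+2$.

### Step 4. The contraction estimate

Put $\lambda'=\lambda/2$, so that $e^{2\lambda'\tau}=c^{1/2}$. Consider two transported densities as in Step 1, in either of two situations:

- they agree at $\sigma_0\in\mathbb R$, and $w(\sigma)=e^{\lambda'|\sigma-\sigma_0|}$;
- $\sigma_0=+\infty$, $\|\delta\gamma\|_{L^2}=O(e^{-\sigma/2})$ as $\sigma\to\infty$, and $w(\sigma)=e^{-\lambda'\sigma}$.

Suppose $\|\delta\tilde G\|_{L^2}\le dw$. We have $\|\delta\tilde G\,\nabla_p\gamma\|_{L^2}\le C\|\delta\tilde G\|_{L^2}\|\gamma\|_{H^3}$. So Duhamel's formula gives
$$\|\delta\gamma(\sigma)\|_{L^2}\le C\Big|\int_{\sigma_0}^\sigma e^{2\eta|\sigma-s|}(\cosh s)^{4\eta}\|\delta\tilde G(s)\|_{L^2}\,ds\Big|\le C\theta^{4\eta}dw.$$
By (20),
$$\|\partial_\sigma\delta\tilde M\|_{-1}+\|\delta\tilde S\|_{-1}\le Cdw.$$
Integrating from $\sigma_0$, where $\delta\tilde M$ vanishes, gives $\|\delta\tilde M\|_{-1}\le Cdw/\lambda'$. Thus (9) yields
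$$\|\delta\tilde F^{\rm ret}\|_{L^2}\le Cc^{1/2}\Big(\frac1{\lambda'}+\frac1c\Big)dw\le\frac12dw$$
for large $c$, uniformly in $\sigma_0$.

Taking $\sigma_0=0$, we see that for each datum in $\mathcal D$ the map $\tilde G\mapsto\Pi\tilde F^{\rm ret}$ has a unique fixed point in $C(\mathbb R;\mathcal K)$. Taking $\sigma_0$ arbitrary, two fixed points whose densities agree at one time coincide.

### Step 5. Removing the projection

For $\tilde G=(\tilde E,\tilde B)$ put
$$d(\sigma)=c^{-2}+\|\tilde E-\tilde E_\infty\|_{L^2}+c^{-1}\|\tilde B\|_{L^2},\qquad\varepsilon=c^{-2}+\|f^\circ-f^*\|_{L^2}.$$
On bounded sets of $u$ we have $J=m^3+O(c^{-2})$ and $\Gamma(E,B)=\frac emE+O(c^{-2}|E|+c^{-1}|B|)$. For $\sigma\ge0$, Duhamel's formula and (20) therefore give
$$\|\gamma-\gamma_\infty\|_{L^2}\le C\theta^{4\eta}\Big(\varepsilon+\int_0^\sigma d\Big),\qquad \|\partial_\sigma(\tilde\rho-\tilde\rho_\infty)\|_{H^{-1}}\le C\theta^{9\eta-1}\Big(\varepsilon+\int_0^\sigma d\Big).$$
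Negative times are treated in the same way. The Coulomb operator maps $H^{-1}$ distributions with fixed bounded support boundedly to $L^2$. Integrating the second bound and using (21), we obtain
$$\|\tilde E^{\rm ret}-\tilde E_\infty\|_{L^2}+c^{-1}\|\tilde B^{\rm ret}\|_{L^2}\le C\varepsilon+C\Big|\int_0^\sigma e^{-|s|/2}d(s)\,ds\Big|.\tag{$*$}$$

At the fixed point, $d\le c^{-2}+2\|\tilde F^{\rm ret}-(\tilde E_\infty,0)\|_{L^2}$, because $\Pi$ fixes $(\tilde E_\infty,0)$. Also $\|\tilde B^{\rm ret}\|_{L^2}\le C/c$. The kernel in $(*)$ is integrable, so Gronwall's inequality gives
$$\|\tilde F^{\rm ret}-(\tilde E_\infty,0)\|_{L^2}\le C(\varepsilon+c^{-1})\qquad\text{for all }\sigma.$$

Interpolate this with the $H^{7/2}$ bounds. For small $\varepsilon_0$ and large $c$ we get $\|\tilde F^{\rm ret}\|_{H^3}\le K-1$. So $\Pi$ is inactive, and the fixed point is an isolated solution of (VM). Applying Gronwall's inequality to $(*)$ once more gives (6).

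Conversely, an isolated solution satisfying (5) is a fixed point. This proves (a).

### Step 6. The Cauchy problem

Let $(f,F)$ be as in (b). For $\sigma\le2\tau$, the local theory gives $\|\tilde F\|_{H^4}\le K-1$. For $\sigma\ge2\tau$, Lemma 2 gives $\tilde F=\tilde F^{\rm ret}$ on $\mathbb B_R$.

As long as $\tilde F\in\mathcal K$, inequality $(*)$ holds for $\sigma\ge2\tau$, and the initial layer contributes $O(1/c)$ to its integral. Thus
$$\|\tilde F-(\tilde E_\infty,0)\|_{L^2}\le C/c\qquad(\sigma\ge2\tau).$$
As in Step 5, $\|\tilde F\|_{H^3}\le K-1$. By continuity, the solution is global for $t\ge0$ and satisfies this bound.

Apply Step 2 with $\eta/16$ in place of $\eta$, and (9) with $\alpha=3$. This gives $\|\tilde F\|_{H^4}\le C\theta^{\eta/2}$. Then (19) gives $\|\gamma\|_{H^4}\le C\theta^{6\eta}$.

Let $\mathcal Y$ consist of those $\tilde G\in C(\mathbb R;\mathcal K)$ such that, for $\sigma\ge0$,
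$$\|\tilde G-\tilde F\|_{L^2}\le2Ke^{-\lambda'(\sigma-2\tau)},\qquad\|\tilde G-\tilde F\|_{H^3}\le2Ke^{1-\sigma}.$$
This set is nonempty, and it is complete for the metric $\sup_{\sigma\in\mathbb R}e^{\lambda'\sigma}\|\delta\tilde G\|_{L^2}$. For $\tilde G\in\mathcal Y$ define
$$\gamma_G(\sigma)=\lim_{s\to\infty}U_G(\sigma,s)\gamma(s)\ge0.$$
For $\sigma\ge0$, Duhamel's formula gives
$$\gamma_G(\sigma)-\gamma(\sigma)=\int_\sigma^\infty U_G(\sigma,s)\big[\theta^{-\eta}\,\Gamma(u)(\tilde G-\tilde F)\cdot\nabla_p\gamma\big](s)\,ds.$$
By (19) and the $H^4$ bound for $\gamma$, this integral converges in $H^3$, with norm at most $Ce^{-(1-5\eta)\sigma}$. In particular the limit exists.

At $\sigma=0$ the integral has $L^2$ norm $O(\tau+1/\lambda')=O(1/c)$. By interpolation, $\|\tilde G-\tilde F\|_{L^\infty}\le Ce^{-\lambda'(\sigma-2\tau)_+/3}$. So the backward characteristics of the two fields, from a common point at any time $s\ge0$, stay $O(1/c)$ apart on $[0,s]$.

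Hence $\gamma_G(0)$ corresponds to a datum in $\mathcal D$, provided $\beta$ is large enough and then $c$ is large. We fix such a $\beta$. This is not circular, because the constants used so far in this step depend only on $f^*$, $r$ and $K$.

Consider the map $\tilde G\mapsto\Pi\tilde F^{\rm ret}[\gamma_G]$. Step 4 with $\sigma_0=\infty$, applied to $\gamma_G$ and $\gamma$, gives
$$\|\tilde F^{\rm ret}[\gamma_G]-\tilde F\|_{L^2}\le Ke^{-\lambda'(\sigma-2\tau)},\qquad\sigma\ge2\tau.$$
For $\sigma\ge1$, interpolation with (21) bounds the $H^3$ norm of this difference by $Ce^{-\lambda'(\sigma-2\tau)/7}\le e^{-\sigma}$. So $\Pi$ is inactive there. For the remaining $\sigma$, the bounds defining $\mathcal Y$ hold automatically.

The map therefore preserves $\mathcal Y$, and by Step 4 it is a contraction. Its fixed point is one of the isolated solutions in (a). The estimate in (b) follows from the definition of $\mathcal Y$, the bound for $\delta\gamma$ in Step 4, and $e^\sigma\ge1+t$.

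### Step 7. Scattering

By Step 2, $\tilde M_k$ converges in $H^2$ to a limit $\tilde M_k^+$, with error $O(t^{-1/2})$. In the variables $(t',x')$ of that step, $\theta/\theta_0=1+t'+O(t_0^{-2})$. Using the $H^{5/2}$ bound, the rescaled sources converge in $H^2$, at the same rate, to
$$(1+t')^{-3}\tilde M_k^+\big(x'/(1+t')\big).$$
By (7), $\tilde F=\tilde F^++O(t^{-1/2})$ uniformly on $\mathbb B_R$, for some $\tilde F^+\in\mathcal K$.

Along a particle, $u=u^++O(t^{-1})$ and $q=u^++O(t^{-1/2})$. Hence
$$\tfrac d{dt}(x-tu)=-t^{-1}\Gamma(u^+)\tilde F^+(u^+)+O(t^{-3/2}).$$
So the modified scattering data
$$u^+=\lim_{t\to\infty}u(t),\qquad y^+=\lim_{t\to\infty}\big[x(t)-tu(t)+\log t\;\Gamma(u^+)\tilde F^+(u^+)\big]\tag{22}$$
exist. The convergence is uniform over the particles and over $c\in[c_0,\infty]$.

Let $f(0)=f^*$ and $c\to\infty$. By Steps 5 and 6 and interpolation, $\tilde F^+$ converges uniformly to its (VP) counterpart, and the characteristics converge on bounded time intervals. We may therefore exchange the limits $t\to\infty$ and $c\to\infty$ in (22). This proves (c). $\square$

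### Dispersive data

Steps 4 and 5 also apply with $c=\infty$ and the Coulomb field in place of $F^{\rm ret}$. They show that smooth data in $\mathcal D$ have $\tilde\rho$ bounded, with bounded support, and so are dispersive. This proves openness. Taking $f^*=0$ covers small data.

For one spherically symmetric species the force is radial and points outward, so $\ddot x=a(t)x$ with $a\ge0$. Let $P$ be the projection orthogonal to $x(0)$. Since $Px(0)=0$,
$$|x(t)|\ge|Px(t)|\ge|t|\,|Pv(0)|/m.$$
The charge in $\mathbb B_\ell$ at time $t$ is therefore at most $C\ell^2/t^2$ in absolute value. Gauss's law gives $|E_\infty|\le C/t^2$. Thus Theorem 2 applies to open sets of arbitrarily large data without symmetry.
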